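\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{cite}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\ }

\title{\bfseries The cyclicity of saddle loops in quadratic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\hrule

\begin{abstract}
We determine the number of limit cycles that can bifurcate from a homoclinic loop
through a hyperbolic saddle in the family of all planar quadratic systems. This
number is exactly two if the saddle has zero trace, and exactly one otherwise.
No integrability or genericity is assumed. The main step is global: a quadratic
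system with a singular point of zero trace has at most one limit cycle not
surrounding that point, and a loop through such a point has nonzero divergence
integral unless it surrounds a center. In particular, the maximum number of limit
cycles of a quadratic system with a weak saddle is one. The proof compares the two
halves of a closed curve at equal half-widths in Li\'enard coordinates.
\end{abstract}

\vspace{1em}
\hrule

\section{Introduction}

The second part of Hilbert's sixteenth problem asks how many limit cycles a planar
polynomial system of given degree can have; see \cite{Ily}. It is open already for
quadratic systems
\begin{equation}\label{sys}
\dot x=P(x,y),\qquad \dot y=Q(x,y),\qquad \deg P,\ \deg Q\le2 .
\end{equation}
Four limit cycles can occur \cite{CW,Shi}. A recent preprint \cite{OA1} claims that
a uniform bound exists in every degree, but no explicit bound is known for
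\eqref{sys}.

A local form of the problem, which underlies the program of Dumortier, Roussarie and
Rousseau \cite{DRR}, concerns the limit cycles born from one invariant set $\Gamma$.
Identify $X=(P,Q)$ with a point of $\mathbb R^{12}$. The \emph{cyclicity} of $\Gamma$
is the least $k$ such that every quadratic field close enough to $X$ has at most $k$
limit cycles in some fixed neighborhood of $\Gamma$. Bautin \cite{Bautin} proved that
a focus or a center has cyclicity at most three. The simplest graphic is a
\emph{saddle loop}, formed by a hyperbolic saddle $S$ and one homoclinic orbit.

\begin{problem}\label{prob}
Determine the cyclicity of an arbitrary saddle loop of system \eqref{sys}.
\end{problem}

If $\dv X(S)\ne0$, the theorem of Andronov and Leontovich \cite{AL} gives the bound
one. Otherwise $S$ is called a \emph{weak saddle}, and the integral
\[
\Lambda(\Gamma)=\int_\Gamma \dv X\,dt
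\]
converges. Roussarie \cite{R86,R89} proved that the cyclicity is finite, and bounded
it by the position of the first nonzero term in the Dulac expansion of the
displacement. In particular it is at most two if $\Lambda(\Gamma)\neq0$. The saddle
quantities in this expansion are algebraic, and for quadratic systems they were studied
by Cai \cite{Cai} and by Joyal and Rousseau \cite{JR}. The other coefficients, beginning
with $\Lambda(\Gamma)$, are integrals along a curve that is in general not explicit.

For integrable systems the curve is explicit. Horozov and Iliev \cite{HI} and Iliev
\cite{Iliev} showed that Hamiltonian quadratic loops have cyclicity two. He and Li
\cite{HL} treated reversible loops, and Han \cite{Han} obtained the value two for
integrable non-Hamiltonian loops apart from one case. For other graphics of integrable
quadratic systems, see \cite{GI,MV}. To our knowledge, Problem~\ref{prob} has remained
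open for non-integrable systems. The first theorem solves it in all cases.

\begin{theorem}\label{thmA}
Let $\Gamma$ be a saddle loop of system \eqref{sys} through the saddle $S$. The
cyclicity of $\Gamma$ is exactly one if $\dv X(S)\neq0$, and exactly two if
$\dv X(S)=0$.
\end{theorem}

It rests on a global statement, in which $S$ may be of any type.

\begin{theorem}\label{thmB}
Let $S$ be a singular point of system \eqref{sys} with $\dv X(S)=0$.
\begin{enumerate}
\item[(i)] At most one limit cycle does not surround $S$. If it exists, it is
hyperbolic.
\item[(ii)] If $\Gamma$ is a saddle loop through $S$, then either
$\Lambda(\Gamma)\ne0$ or $\Gamma$ bounds the period annulus of a center. In both
cases the system has no limit cycles.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
The maximum number of limit cycles of a quadratic system with a weak saddle is one.
\end{corollary}

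Special cases of Theorem~\ref{thmB}(i) are known. Uniqueness is classical in the
presence of an invariant line \cite{C89}. For a weak focus $S$, Zhang and Cai
\cite{ZC} proved the bound under further assumptions on the singular points, and
related statements occur in the work on the distribution of limit cycles over two
nests; see \cite{Zeg} and its references. Our main interest is the case of a saddle.

We use the half-width and midpoint coordinates of \cite{OA2,CCT}. The comparison of
the two halves of an orbit at equal half-widths, Lemma~\ref{comp}, and the formula for
$\Lambda$ in Lemma~\ref{width} are adapted from Chen, Lu, Wang and Zhang
\cite[Section 3]{CLWZ}, who used them for trinomial Li\'enard systems. Here one half
may end at a saddle, and the curvature hypothesis is needed only on a restricted set
of pairs. The division of the displacement in an ideal, used in
Section~\ref{sec4}, follows Roussarie \cite{R89}. All of these steps are proved below.

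Section~\ref{sec2} gives a Li\'enard description of the closed curves in question and
a criterion for their stability. Theorem~\ref{thmB} is proved in Section~\ref{sec3},
and Theorem~\ref{thmA} and Corollary~\ref{cor} in Section~\ref{sec4}.

\section{A Li\'enard description of the ovals of system (\ref{sys})}\label{sec2}

Fix a singular point $S$ with $\dv X(S)=0$. An \emph{oval} is a periodic orbit that
does not surround $S$, or a saddle loop through $S$. We write $\Omega$ for the open
region bounded by an oval $\Gamma$.

The derivative of the return map on the inner side of $\Gamma$ tends to
$e^{\Lambda(\Gamma)}$ at $\Gamma$. For a loop this follows from the usual formula for
that derivative by dominated convergence, since $\dv X$ vanishes at $S$. The number
$\Lambda(\Gamma)$ is unchanged by smooth changes of coordinates and positive changes
of time, because these add an exact differential to $\dv X\,dt$.

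The first lemma is classical \cite{C66}.

\begin{lemma}\label{convex}
The region bounded by a periodic orbit or a saddle loop is convex. It contains at
most one singular point, and that point is nondegenerate.
\end{lemma}

\begin{proof}
Along a line, the normal component of $X$ is a polynomial of degree at most two. It
vanishes identically only if the line is invariant, and an invariant line cannot
meet the region. If the region were not convex, some line would cross its boundary
transversally at least four times, in alternating directions. The normal component
would then have three zeros, which is impossible.

At the two ends of a chord, the normal component has opposite signs, or it vanishes
at an end that is the saddle. Hence it has at most one zero on the open chord, counted
with multiplicity. Two singular points would give two zeros. A degenerate singular
point would give a double zero on the line directed by the kernel of $DX$.
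\end{proof}

Let $P_2,Q_2$ be the quadratic parts of $P,Q$. The cubic form $xQ_2-yP_2$ vanishes in
some real direction, which we take as the direction of the $y$-axis. Then
\begin{equation}\label{PQ}
P=p(x)+u(x)y,\qquad Q=q_0(x)+q_1(x)y+qy^2,
\end{equation}
where $u$ is affine. Put $\varepsilon=u'$. On an interval where $u\neq0$, let
$y_0=-p/u$, let $E>0$ solve $uE'=-(\varepsilon+q)E$, and define
\begin{equation}\label{fg}
f(x)=-E\,\dv X(x,y_0(x)),\qquad g(x)=-E^2u\,Q(x,y_0(x)).
\end{equation}
Substituting $y=y_0+P/u$ in $\dot P=P_xP+uQ$ gives
\[
\dot P=uQ(x,y_0)+\dv X(x,y_0)\,P+(\varepsilon+q)P^2/u .
\]
Let $F$ be a primitive of $f$, and put $V=EP$ and $Y=V+F(x)$. After multiplying the
field by $E$ we obtain $\dot x=V$, $\dot V=-fV-g$, that is,
\begin{equation}\label{lien}
\dot x=Y-F(x),\qquad \dot Y=-g(x).
\end{equation}

\begin{lemma}\label{range}
Let $J=[x_-,x_+]$ be the projection of an oval $\Gamma$ on the $x$-axis, let
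$J^\circ$ be its interior, and let $x_S$ be the abscissa of $S$.
\begin{enumerate}
\item[(i)] $u\ne0$ on $J$, $x_S\notin J^\circ$, and $(x,y_0(x))\in\Omega$ for all
$x\in J^\circ$.
\item[(ii)] $g$ has exactly one zero $x_0$ in $J^\circ$, and $g'(x_0)>0$. The
quotient $f/g$ is analytic at $x_-$ and $x_+$.
\item[(iii)] Either $f\equiv0$, or $f$ changes sign in $J^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a vertical line where $u=0$, the function $P$ is constant. So the line is invariant
or is crossed in one direction only, and it cannot meet $\Gamma$. Note that an
invariant line through a saddle contains two opposite separatrices.

For $x\in J^\circ\setminus\{x_S\}$, the function $P$ changes sign on the vertical
chord, so $(x,y_0(x))\in\Omega$. The same holds for $x=x_S$ if $\Gamma$ is periodic.
Since $S\notin\Omega$, we get $x_S\notin J^\circ$ in that case.

At an endpoint of $J$ other than $x_S$, the curve has a regular point with $V=0$ and
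$\dot V=-g\neq0$. There $g$ is negative at $x_-$ and positive at $x_+$. If $\Gamma$ is
a loop, then $g(x_S)=0$ and $g'(x_S)<0$. If moreover $x_S\in J^\circ$, then $g$ has
two more zeros in $J^\circ$, contrary to Lemma~\ref{convex}. This proves (i).

In all cases $g<0$ just to the right of $x_-$ and $g>0$ just to the left of $x_+$. By
Lemma~\ref{convex}, $g$ has a single zero in $J^\circ$ and it is simple. If $x_S$ is an
endpoint, it is a simple zero of $g$ and a zero of $f$. This proves (ii). Finally,
integrating $\frac{d}{dt}(V^2/2+\int g\,dx)=-fV^2$ along $\Gamma$ gives (iii).
\end{proof}

Let $O$ be the singular point over $x_0$ and put $z=G(x)=\int_{x_0}^xg$. The indices
$1$ and $2$ refer to $x\ge x_0$ and $x\le x_0$. On each side write $F=\varphi_i(z)$,
$0\le z\le H_i$, where $H_1=G(x_+)$ and $H_2=G(x_-)$. The function $\varphi_i$ is
continuous, and $\varphi_i'=f/g$ is continuous on $(0,H_i]$. Each half of $\Gamma$ is
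the graph of a solution of
\begin{equation}\label{arc}
\frac{dz}{dY}=\varphi_i(z)-Y .
\end{equation}
For $0\le h<H_i$ it meets the level $z=h$ at two ordinates
$\alpha_i(h)<\varphi_i(h)<\beta_i(h)$. Both tend to $\varphi_i(H_i)$ as $h\to H_i$,
and
\begin{equation}\label{ab}
\alpha_i'=\frac1{\varphi_i-\alpha_i},\qquad \beta_i'=-\frac1{\beta_i-\varphi_i}.
\end{equation}
The two halves have the same ordinates at $h=0$. Thus the half-width
$r=(\beta_i-\alpha_i)/2$ decreases strictly from a common value $r_*$ to $0$, and we
may use it as the parameter. Write $h=h_i(r)$ and set
\[
U_i(r)=\frac{\alpha_i+\beta_i}{2},\qquad M_i(r)=U_i(r)-\varphi_i(h_i(r)),\qquad
D=M_2-M_1 .
\]
Then $|M_i|<r$ for $r>0$, $h_i(r_*)=0$ and $U_1(r_*)=U_2(r_*)$.

\begin{lemma}\label{width}
For $0<r<r_*$,
\begin{equation}\label{ode}
h_i'=-\frac{r^2-M_i^2}{r},\qquad U_i'=-\frac{M_i}{r},\qquad
(rM_i)'=(r^2-M_i^2)\,\varphi_i'(h_i).
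\end{equation}
Moreover,
\begin{equation}\label{Lam}
\Lambda(\Gamma)=4\int_0^{r_*}\Big(\frac{M_2}{r^2-M_2^2}-\frac{M_1}{r^2-M_1^2}\Big)dr .
\end{equation}
If $D$ does not change sign, then
\begin{equation}\label{LD}
|\Lambda(\Gamma)|\ge4\int_0^{r_*}\frac{|D|}{r^2}\,dr .
\end{equation}
\end{lemma}

\begin{proof}
Since $\varphi_i-\alpha_i=r-M_i$ and $\beta_i-\varphi_i=r+M_i$, equations \eqref{ab}
give $dr/dh=-r/(r^2-M_i^2)$ and $dU_i/dh=M_i/(r^2-M_i^2)$. This yields \eqref{ode}.
Using $dt=dx/V$ on the four arcs of $\Gamma$, we find
\[
\Lambda(\Gamma)=-\int_\Gamma f\,dt
=2\int_0^{r_*}\big(\varphi_2'(h_2)-\varphi_1'(h_1)\big)\,dr .
\]
By \eqref{ode}, the function $T_i=\artanh(M_i/r)$ satisfies
$T_i'=\varphi_i'(h_i)-2M_i/(r^2-M_i^2)$. Since $\varphi_i'$ is bounded near $H_i$,
the last equation of \eqref{ode} gives $M_i=O(r^2)$, so $T_i(0^+)=0$. Also
$T_1(r_*)=T_2(r_*)$. Integration gives \eqref{Lam}. Finally, the derivative of
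$M\mapsto M/(r^2-M^2)$ on $(-r,r)$ is at least $r^{-2}$, which gives \eqref{LD}.
\end{proof}

\begin{lemma}\label{comp}
Let $\Phi_i$ be Lipschitz on $[0,b_i]$, $i=1,2$, with $\Phi_2>\Phi_1$ on
$(0,\min(b_1,b_2)]$. Then the equations $Z_i'=\Phi_i(Z_i)-Y$ cannot have solutions on
the same compact interval that are positive inside it and vanish at both ends.
\end{lemma}

\begin{proof}
Extend the function with the shorter domain by keeping $\Phi_2-\Phi_1$ constant. Then
\[
(Z_2-Z_1)'=A(Y)(Z_2-Z_1)+(\Phi_2-\Phi_1)(Z_1)
\]
with $A$ bounded, and the last term is positive inside the interval. As $Z_2-Z_1$
vanishes at the left end, it is positive at the right end. This is a contradiction.
\end{proof}

\begin{theorem}\label{crit}
Suppose that $x_-<0<x_0$ and that $xf(x)>0$ on $J^\circ\setminus\{0\}$. Put
$\psi=g/f$.
\begin{enumerate}
\item[(i)] There are $\xi_2<0<x_0<\xi_1$ in $J^\circ$ with $F(\xi_1)=F(\xi_2)$ and
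$\psi(\xi_1)>\psi(\xi_2)>0$.
\item[(ii)] Suppose in addition that, for all $x_2<0<x_0<x_1$ in $J^\circ$,
\begin{equation}\label{H}
F(x_1)<F(x_2)\ \text{ and }\ \psi(x_1)=\psi(x_2)
\quad\Longrightarrow\quad
\frac{\psi'(x_1)}{f(x_1)}>\frac{\psi'(x_2)}{f(x_2)} .
\end{equation}
Then $D>0$ on $(0,r_*)$, and hence $\Lambda(\Gamma)>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $U=U_2-U_1$ and $\delta=\varphi_2(h_2)-\varphi_1(h_1)$. By \eqref{ode},
\begin{equation}\label{UD}
D=U-\delta,\qquad U(r)=\int_r^{r_*}\frac{D(\rho)}{\rho}\,d\rho,\qquad (rU)'=\delta,
\end{equation}
and
\begin{equation}\label{hh}
h_2(r)-h_1(r)=\int_r^{r_*}\frac{M_1^2-M_2^2}{\rho}\,d\rho .
\end{equation}
We shall use that $F\le F(x_0)$ on $[0,x_0]$. Thus a point to the left of $x_0$ at
which $F>F(x_0)$ is negative.

\step{Step 1. Proof of (i).}
Since $f(x_0)>0$, we have $\delta<0$ for $r<r_*$ near $r_*$. The function $rU$
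vanishes at $0$ and at $r_*$, so $\delta$ has a largest zero $r_1$ in $(0,r_*)$. By
\eqref{UD}, $U>0$ and $D>0$ on $[r_1,r_*)$. Since $\varphi_1'>0$, \eqref{ode} gives
$M_1>0$. Hence $M_2>M_1>0$ on $[r_1,r_*)$, and $h_2(r_1)<h_1(r_1)$ by \eqref{hh}.

The half-width $r_1$ therefore gives a negative and a positive point with the same
value of $F$, and $G$ is larger at the positive one. Follow the pairs
$\xi_2\le0\le\xi_1$ with equal $F$, from $(0,0)$ to this pair. Along them
\[
\frac{d}{dF}\big(G(\xi_1)-G(\xi_2)\big)=\psi(\xi_1)-\psi(\xi_2),
\]
so $\psi(\xi_1)>\psi(\xi_2)$ somewhere. Since $\psi>0$ on $(x_-,0)$ and $\psi\le0$ on
$(0,x_0]$, this proves (i).

\step{Step 2. Proof of (ii).}
Suppose that $D$ has a zero in $(0,r_*)$, and let $\hat r$ be the largest. Then $D>0$
on $(\hat r,r_*)$, so $D'(\hat r)\ge0$, and $\delta(\hat r)=U(\hat r)>0$ by
\eqref{UD}. With $\hat h_i=h_i(\hat r)>0$, put
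\[
\Phi_i(Z)=\varphi_i(\hat h_i+Z)-\varphi_i(\hat h_i),\qquad \Theta=\Phi_2-\Phi_1 .
\]
We have $\Theta(0)=0$. The last equation of \eqref{ode} and $D'(\hat r)\ge0$ give
$\Theta'(0)\ge0$.

Let $0\le Z<\min_i(H_i-\hat h_i)$ satisfy $\Theta(Z)\ge0$ and $\Theta'(Z)=0$. Let
$x_i$ be the point of side $i$ with $G(x_i)=\hat h_i+Z$. Then
\[
F(x_2)-F(x_1)=\delta(\hat r)+\Theta(Z)>0,
\]
so $x_2<0$. Moreover $\psi(x_1)=\psi(x_2)>0$. Since
$\varphi_i''=-\psi'/(f\psi^3)$, condition \eqref{H} gives $\Theta''(Z)>0$.

Consequently $\Theta'>0$ for small $Z>0$, and $\Theta'$ has no first positive zero.
Thus $\Phi_2>\Phi_1$ at all positive points of their common domain. Now translate the
part $z\ge\hat h_i$ of the $i$-th half of $\Gamma$ by
$(-\varphi_i(\hat h_i),-\hat h_i)$ in the $(Y,z)$-plane. It solves
$Z'=\Phi_i(Z)-Y$ on $[M_i(\hat r)-\hat r,\,M_i(\hat r)+\hat r]$ and vanishes at both
ends. The two intervals coincide because $D(\hat r)=0$. This contradicts
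Lemma~\ref{comp}. Hence $D>0$, and $\Lambda(\Gamma)>0$ by \eqref{Lam}.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec3}

We first prove the following alternative.

\begin{lemma}\label{alt}
Every oval $\Gamma$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $H_1=H_2$, $\varphi_1\equiv\varphi_2$, $D\equiv0$, $\Lambda(\Gamma)=0$, and
$\Gamma$ bounds a region of periodic orbits around the center $O$.
\item[(b)] $D$ has no zero in $(0,r_*)$, and $\Lambda(\Gamma)\,\dv X(O)<0$.
\end{enumerate}
In particular, \eqref{LD} holds for every oval.
\end{lemma}

\begin{proof}
Suppose that $\varphi_1,\varphi_2$ are Lipschitz and agree on their common domain. By
uniqueness for \eqref{arc}, the two halves of $\Gamma$ have the same image in the
$(Y,z)$-plane, and so do the two halves of each orbit inside $\Gamma$. Then (a) holds.
This covers the case $f\equiv0$, so assume from now on that $f\not\equiv0$.

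\step{Step 1. A normal form.}
Place $S$ at the origin in \eqref{PQ}. Then $p(0)=q_0(0)=0$ and
$\dv X=\mu y+nx$, where $\mu=\varepsilon+2q$ and $n$ is a constant. If $\mu=0$, then
$f=-nEx$ does not change sign in $J^\circ$, contrary to Lemma~\ref{range}. So
$\mu\ne0$. Replacing $y$ by $y+nx/\mu$, we arrange that $n=0$. Then $q_1=-p'$ and
$f=\mu Ep/u$.

The polynomial $p$ vanishes at $x_S$ and changes sign in $J^\circ$, so its other zero
lies in $J^\circ$. Move that zero to $x=0$ and normalize $u(0)=E(0)=1$. The system
becomes
\begin{equation}\label{nf}
\dot x=p(x)+(1+\varepsilon x)y,\qquad
\dot y=\ell(x)k(x)-p'(x)y+qy^2,\qquad p=x\ell(x),
\end{equation}
where $\ell$ and $k$ are affine and $\ell$ vanishes only at $x_S$. This form is
preserved by $(x,y)\mapsto(-x,-y)$, and by $(y,t)\mapsto(-y,-t)$, which changes the
sign of $\ell$ and keeps $\mu$. Statements (a) and (b) are invariant under these
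changes. We may therefore assume that
\[
x_0\ge0,\qquad L:=\mu\ell>0\ \text{ on }J^\circ .
\]

By \eqref{fg},
\begin{equation}\label{psi0}
f=\frac{ExL}{u},\qquad
\psi=\frac gf=-\frac E\mu\Big(\frac{u^2k}{x}+up'+qp\Big).
\end{equation}
Put $\gamma=\varepsilon-q$, $w=Eu^2$ and $\omega(x)=\int_0^xEu$. The equation for $E$
gives
\[
w=1+\gamma\omega,\qquad
\big(E(up'+qp)\big)'=p''Eu-\frac{q(\varepsilon+q)}{\mu}\,f .
\]
Hence
\begin{equation}\label{psi}
\psi=\mathrm{const}+\kappa F+\chi,\qquad \chi=\eta\,\omega-\frac{m\,w}{x},
\end{equation}
with the constants
\[
\kappa=\frac{q(\varepsilon+q)}{\mu^2},\qquad \eta=-\frac{p''+\gamma k'}{\mu},\qquad
m=\frac{k(0)}{\mu}.
\]
Since $g(0)=-mL(0)$, we have $m>0$ if $x_0>0$ and $m=0$ if $x_0=0$.

\step{Step 2. The case $m=0$.}
Here $\varphi_1$ and $\varphi_2$ are Lipschitz and strictly increasing, and their
inverses have derivative $\psi$. At points $x_2<0<x_1$ with equal $F$,
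\[
\psi(x_1)-\psi(x_2)=\eta\,(\omega(x_1)-\omega(x_2)),
\]
and $\omega$ is strictly increasing. If $\eta\ne0$, then $\varphi_1-\varphi_2$ has a
strict sign at all positive points of the common domain. This contradicts
Lemma~\ref{comp} applied to the two halves of $\Gamma$. So $\eta=0$, the two functions
agree, and (a) holds.

\step{Step 3. The case $m>0$ and $\kappa\ge0$.}
When $m>0$, we have $\dv X(O)<0$, and (b) follows from Theorem~\ref{crit} once
\eqref{H} is verified. Differentiating \eqref{psi} gives
\begin{equation}\label{N}
\frac{\psi'}{f}=\kappa+\frac{Eu}{x^2}\,\frac{N}{f},\qquad
N(x)=\eta x^2+m(1+qx)=mu+x^2\Big(\eta-\frac{m\gamma}{x}\Big).
\end{equation}
Let $x_1,x_2$ satisfy the hypotheses of \eqref{H}. Since $f(x_1)>0>f(x_2)$, it
suffices to prove that $N(x_1)>0$ and $N(x_2)>0$.

We claim that, for any $t_2<0<t_1$ in $J^\circ$,
\begin{equation}\label{pair}
\chi(t_1)\ge\chi(t_2)\quad\Longrightarrow\quad
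\eta>0\ \text{ and }\ \eta>\frac{m\gamma}{t_i}\quad(i=1,2).
\end{equation}
Indeed, with $\Delta=\omega(t_1)-\omega(t_2)>0$, the hypothesis reads
\[
\eta\Delta\ge m\Big(\frac{w(t_1)}{t_1}+\frac{w(t_2)}{|t_2|}\Big),
\]
so $\eta>0$. Also $\gamma\Delta=w(t_1)-w(t_2)$. If $\gamma>0$, then
$w(t_1)>\gamma\Delta$, and so $\eta>m\gamma/t_1$. If $\gamma<0$, then
$w(t_2)>|\gamma|\Delta$, and so $\eta>m\gamma/t_2$. The remaining inequalities have
nonpositive right-hand sides.

If $\kappa\ge0$, then $\chi(x_1)-\chi(x_2)=\kappa(F(x_2)-F(x_1))\ge0$. Now
\eqref{pair} and \eqref{N} give $N(x_1)>0$ and $N(x_2)>0$.

\step{Step 4. The case $m>0$ and $\kappa<0$.}
Now $\varepsilon\neq0$ and $q=-c\varepsilon$ with $0<c<1$. Thus $E=u^{c-1}$,
$w=u^{c+1}$ and $\gamma=(1+c)\varepsilon$. The points $\xi_1,\xi_2$ of
Theorem~\ref{crit}(i) satisfy $\chi(\xi_1)>\chi(\xi_2)$, so \eqref{pair} gives
\begin{equation}\label{eta}
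\eta>0,\qquad \eta>m\gamma/\xi_i\quad(i=1,2).
\end{equation}
Call $x\in J^\circ$ \emph{far} if $u(x)>u^*:=(1+c)/c$, that is, if $1+qx<0$. Far
points have the sign of $\varepsilon$. By \eqref{N}, $N>0$ at all other points.

Write $L=L_0+L_1u$. Since $f\,dx=\varepsilon^{-2}u^{c-2}(u-1)L\,du$, we may choose
\[
\varepsilon^2F=L_1\Big(\frac{u^{c+1}}{c+1}-\frac{u^c}{c}\Big)
+L_0\Big(\frac{u^c}{c}+\frac{u^{c-1}}{1-c}\Big).
\]
With this choice,
\begin{equation}\label{psi2}
\psi=\kappa F+\frac w\gamma\Big(\eta-\frac{m\gamma}{x}\Big).
\end{equation}
Indeed, the two sides differ by a constant, by \eqref{psi}. Each side is $u^{c-1}$
times a rational function, by \eqref{psi0}. As $u^{c-1}$ is not rational, the constant
is zero.

We claim that
\begin{equation}\label{far}
x\text{ far},\quad \bar x\in J^\circ,\quad x\bar x<0,\quad F(x)\le F(\bar x)
\quad\Longrightarrow\quad F(x)>0 .
\end{equation}
If $L_0\ge0$, then $F\ge0$ at $u=u^*$, where the coefficient of $L_1$ vanishes. Since
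$F$ increases away from $x=0$, we get $F(x)>0$. If $L_0<0$, then $L/u$ increases with
$u$ and equals $L(0)>0$ at $u=1$. Since $0<u(\bar x)<1$, we obtain
\[
\varepsilon^2\big(F(\bar x)-F(0)\big)<L(0)\int_0^1u^{c-1}(1-u)\,du
=L(0)\int_1^{u^*}u^{c-1}(u-1)\,du<\varepsilon^2\big(F(x)-F(0)\big).
\]
So the hypotheses of \eqref{far} cannot hold in this case. This proves the claim.

Suppose that $\varepsilon>0$. Then $x_2$ is not far. If $x_1$ is far, then $F(x_1)>0$
by \eqref{far}. Since $\psi(x_1)>0$, $\kappa<0$ and $\gamma>0$, equation \eqref{psi2}
gives $\eta>m\gamma/x_1$. Hence $N(x_1)>0$.

Suppose that $\varepsilon<0$. Then $x_1$ is not far. As $\gamma<0$, the last term of
\eqref{psi2} is negative at $\xi_1$, by \eqref{eta}. Since $\psi(\xi_1)>0$, it follows
that $F(\xi_2)=F(\xi_1)<0$. By \eqref{far}, $\xi_2$ is not far. So if $x_2$ is far,
then $x_2<\xi_2<0$, and \eqref{eta} gives $\eta>m\gamma/\xi_2>m\gamma/x_2$. Hence
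$N(x_2)>0$.

Thus \eqref{H} holds in all cases, and the lemma is proved.
\end{proof}

We now prove Theorem~\ref{thmB}. Suppose that some oval is a limit cycle. It is of
type (b), so it is hyperbolic. We show that there is no other oval.

In the coordinates of Step 1 we have $\mu\neq0$ and $p\not\equiv0$. By
Lemma~\ref{range}, the projection of every oval contains the zero of $p$ other than
$x_S$ in its interior. Every oval therefore surrounds the point of the curve $y=y_0(x)$
over that zero. So a second oval would be nested with the first. By
Lemma~\ref{convex}, the two would surround the same point $O$, with $\dv X(O)\ne0$.

The closed annulus between them contains no singular point, except possibly $S$ on
its outer boundary. All periodic orbits in the annulus are ovals around $O$, hence of
type (b). Reversing time if necessary, we may assume that all ovals in the annulus
have $\Lambda<0$. They all attract the nearby orbits of the annulus. But by the
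Poincar\'e--Bendixson theorem, a nonperiodic orbit in the open annulus has one of these
ovals as its $\alpha$-limit set. This contradiction proves (i).

The alternative in (ii) is contained in Lemma~\ref{alt}. By Lemma~\ref{convex} and
the index theorem, a periodic orbit cannot surround a saddle. So in (ii) a limit cycle
would be an oval different from the loop, which was just excluded. \qed

\section{Proof of Theorem \ref{thmA}}\label{sec4}

Write $X_\lambda$, $\lambda\in\mathbb R^{12}$, for the quadratic fields, and let
$\Gamma$ be a saddle loop of $X=X_{\lambda_0}$ through $S$. By Lemma~\ref{convex},
there is an affine function $A$ that vanishes at $S$ and is positive on
$\Gamma\setminus\{S\}$. The quadratic field $W(\mathbf x)=A(\mathbf x)(\mathbf x-S)$
has zero linear part at $S$. By convexity, $X\wedge W$ does not change sign on
$\Gamma$, and it does not vanish identically. So the Melnikov integral of $W$ is
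nonzero, and the deformation $X+\tau W$ breaks the loop with nonzero speed.

If $\dv X(S)\neq0$, the Andronov--Leontovich theorem \cite{AL} now shows that the
cyclicity is exactly one. Assume from now on that $\dv X(S)=0$. The letter $C$ denotes
positive constants that do not depend on $s$, $\lambda$ or $\tau$.

\step{Step 1. The displacement function.}
Let $1+a_1(\lambda)$ be minus the ratio of the stable to the unstable eigenvalue of
the saddle, so that $a_1(\lambda_0)=0$. The two invariant manifolds depend
holomorphically on complex $\lambda$ near $\lambda_0$. Straightening them, we write
the orbits near the saddle as solutions of
\[
v_1\frac{dv_2}{dv_1}=-v_2\big(1+a_1+K(v_1,v_2,\lambda)\big),\qquad K(0,0,\lambda)=0 .
\]
A change of $v_2$ that linearizes the restriction to $v_1=0$ makes $K(0,v_2)=0$.
Multiplying $v_2$ by $\exp\int_0^{v_1}K(t,0)\,dt/t$ then makes $K(v_1,0)=0$ as well.
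After a rescaling, $|K|\le|v_1v_2|$ for $|v_1|,|v_2|\le2$. These coordinates are real
for real $\lambda$, and we let $\Gamma$ follow the positive half-axes.

Let $\mathcal D(s)$ be the value at $v_1=1$ of the solution through $(s,1)$. Take
$s=e^{-T}$ with $|\operatorname{Im}T|\le1$ and $\operatorname{Re}T$ large, and assume
$|a_1|\le1/8$. Along the path $v_1=e^{(t-1)T}$, $0\le t\le1$,
\[
\log(v_1v_2)=-T-a_1Tt-T\int_0^tK\,dt' .
\]
As long as the last term has modulus at most $1/4$, we have $|v_2|<2$ and
$|v_1v_2|\le C|s|^{7/8}$. That term is then $O(|T||s|^{7/8})$, so the bound persists
up to $t=1$. Hence $\mathcal D(s)=s^{1+a_1}+O(|s|^{3/2})$.

The backward transition along the loop from $v_2=1$ to $v_1=1$ is holomorphic. Write
it as $a_0(\lambda)+(1+a_2(\lambda))s+O(s^2)$. The periodic orbits near $\Gamma$
correspond to the small positive zeros of the difference of the two maps,
\begin{equation}\label{d}
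d(s,\lambda)=s^{1+a_1}-a_0-(1+a_2)s+R(s,\lambda).
\end{equation}
Cauchy's estimates in $s$ give $s_0>0$ and a complex neighborhood $\mathcal W$ of
$\lambda_0$ such that
\begin{equation}\label{R}
|s^{j}\partial_s^jR(s,\lambda)|\le Cs^{3/2}\qquad(j=0,1,2,\ \ 0<s<s_0,\ \
\lambda\in\mathcal W).
\end{equation}

The deformation by $W$ changes $a_0$ to first order and keeps $a_1=0$. The deformation
by $\mathbf x-S$ changes $a_1$ to first order. So $(a_0,a_1)$ is a submersion at
$\lambda_0$, and
\[
\mathcal M=\{\lambda\in\mathbb R^{12}\text{ near }\lambda_0:\ a_0=a_1=0\}
\]
is an analytic manifold of codimension two. For $\lambda\in\mathcal M$, the field
$X_\lambda$ has a loop $\Gamma_\lambda$ through a weak saddle. Computing the derivative
of its return map from \eqref{d} gives
\begin{equation}\label{a2}
1+a_2(\lambda)=e^{-\Lambda(\Gamma_\lambda)} .
\end{equation}

\step{Step 2. The divergence integral controls the displacement.}
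We claim that if $a_2(\lambda_0)=0$, then for each fixed $s\in(0,s_0)$ there is a
constant $C_s$ such that
\begin{equation}\label{key}
|d(s,\lambda)|\le C_s|a_2(\lambda)|\qquad\text{for all }\lambda\in\mathcal M
\text{ near }\lambda_0 .
\end{equation}
Suppose not. Apply the curve selection lemma \cite{Loj} at $(\lambda_0,0)$ to the
semianalytic set of pairs $(\lambda,e)\in\mathcal M\times(0,\infty)$ with
$a_2(\lambda)^2<e\,d(s,\lambda)^2$. It gives an analytic arc $\lambda(\tau)$ in
$\mathcal M$ with $\lambda(0)=\lambda_0$ and
\begin{equation}\label{small}
d(s,\lambda(\tau))\not\equiv0,\qquad
a_2(\lambda(\tau))=o\big(d(s,\lambda(\tau))\big)\quad(\tau\to0^+).
\end{equation}
By Puiseux's theorem, after replacing $\tau$ by a power of $\tau$, a real zero
direction of $xQ_2-yP_2$ can be chosen analytically in $\tau$. By
Lemma~\ref{range}(i), $f$ and $g$ are then analytic in $(x,\tau)$ near $J\times\{0\}$.

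At $\tau=0$ the loop is of type (a); let $H=H_1=H_2$. In the coordinate
$\sigma=\operatorname{sgn}(x-x_0)\sqrt{2G}$, after a change of time, system
\eqref{lien} reads
\[
\dot\sigma=Y-\widehat F(\sigma,\tau),\qquad \dot Y=-\sigma .
\]
Here $\widehat F$ is analytic near $(-\sqrt{2H},\sqrt{2H})\times\{0\}$, and it is even
in $\sigma$ at $\tau=0$.

If we delete the odd part of $\widehat F$, the system becomes reversible, and the orbit
through the point $s$ is closed for all small $\tau$. By \eqref{small}, the odd part is
therefore not identically zero. Let $l$ be its exact order in $\tau$. Then
\begin{equation}\label{ord}
d(s,\lambda(\tau))=O(\tau^l),\qquad
\tau^l\le C\int_I|\varphi_1(z)-\varphi_2(z)|\,dz,
\end{equation}
where $I$ is any fixed nondegenerate compact subinterval of $(0,H)$. The second
estimate holds because the leading coefficient of the odd part is a nonzero analytic
function of $\sigma$.

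Write $\Lambda=\Lambda(\Gamma_{\lambda(\tau)})$, which tends to $0$ by \eqref{a2}. By
Lemma~\ref{alt}, inequality \eqref{LD} holds, and $r_*$ stays bounded. The identities
\eqref{UD} and \eqref{hh} use only \eqref{ode}, so they hold for every oval. They give
\[
\sup|U|\le C|\Lambda|,\qquad \sup|h_2-h_1|\le C|\Lambda|,\qquad
\int_0^{r_*}|\delta|\,dr\le C|\Lambda| .
\]
Let $z=h_1(r)\in I$. For small $\tau$, the point $h_2(r)$ lies in a slightly larger
compact subinterval of $(0,H)$, on which $\varphi_2$ is uniformly Lipschitz. So
$|\varphi_1(z)-\varphi_2(z)|\le|\delta(r)|+C|\Lambda|$. Since $|h_1'|\le r_*$,
\[
\int_I|\varphi_1-\varphi_2|\,dz\le C|\Lambda|\le C|a_2(\lambda(\tau))| .
\]
With \eqref{small} and \eqref{ord}, this gives $\tau^l=o(\tau^l)$. This contradiction
proves \eqref{key}.

\step{Step 3. A relative bound for the remainder.}
Put $\nu=|a_0|+|a_1|+|a_2|$. We claim that, for all real $\lambda$ in a neighborhood
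of $\lambda_0$,
\begin{equation}\label{Rnu}
|s^{j}\partial_s^jR(s,\lambda)|\le C\nu(\lambda)\,s^{3/2}\qquad
(j=0,1,2,\ \ 0<s<s_0).
\end{equation}
If $a_2(\lambda_0)\ne0$, this follows from \eqref{R}. Assume that $a_2(\lambda_0)=0$.

We use the following theorem of Cartan \cite[Chapter II, Section D]{GR}. Let
$R_1,\dots,R_k$ be holomorphic near $\lambda_0$, and let $\mathcal I$ be the ideal of
germs that they generate. The bounded holomorphic functions $B$ on $\mathcal W$ whose
germ lies in $\mathcal I$ form a set closed under uniform convergence. Moreover, there
are a neighborhood of $\lambda_0$ and a constant $C$, both independent of $B$, such that
on this neighborhood $B=\sum B_iR_i$ with $|B_i|\le C\sup_{\mathcal W}|B|$.

Let $\mathcal I$ be generated by all the germs $R(s,\cdot)$, $0<s<s_0$. The ring of
germs is Noetherian, so finitely many of them, $R(s_1,\cdot),\dots,R(s_k,\cdot)$,
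already generate $\mathcal I$. By closedness, the $s$-derivatives of $R$ also lie in
$\mathcal I$. Cartan's theorem and \eqref{R} give
\[
|s^{j}\partial_s^jR(s,\lambda)|\le Cs^{3/2}\sum_{i=1}^k|R(s_i,\lambda)| .
\]
By \eqref{d}, $|R(s_i,\lambda)|\le|d(s_i,\lambda)|+C\nu$. Every real $\lambda$ near
$\lambda_0$ is within distance $C(|a_0|+|a_1|)$ of $\mathcal M$, and the functions
$d(s_i,\cdot)$ and $a_2$ are Lipschitz. Hence \eqref{key} gives
$|d(s_i,\lambda)|\le C\nu$, and \eqref{Rnu} follows.

\step{Step 4. The upper bound.}
Suppose that $d(\cdot,\lambda)$ has three zeros in $(0,\bar s)$, where $\bar s$ is
small. By Rolle's theorem there are $t_2<t_1<t_0$ in $(0,\bar s)$ with
\[
\partial_s^2d(t_2)=\partial_sd(t_1)=d(t_0)=0 .
\]
The first equation and \eqref{Rnu} give
$|a_1|\le C\nu\,t_2^{1/2-a_1}\le C\nu\,t_2^{3/8}$. Hence
\[
|t^{a_1}-1|\le C\nu\,\bar s^{1/4}\qquad(t_2\le t<\bar s).
\]
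The second equation now gives $|a_2|\le C\nu\bar s^{1/4}$, and the third gives
$|a_0|\le C\nu\bar s^{1/4}$. Thus $\nu\le C\nu\bar s^{1/4}$, with $C$ independent of
$\bar s$. For small $\bar s$ this forces $\nu=0$. Then $d(\cdot,\lambda)\equiv0$ by
\eqref{Rnu}, and none of the corresponding orbits is isolated. So the cyclicity is at
most two.

\step{Step 5. The lower bound.}
By the Dulac--Kapteyn classification (see \cite{Zol}), the quadratic fields with a
nondegenerate center form a set of codimension three. Since $\mathcal M$ has
codimension two, Theorem~\ref{thmB}(ii) and \eqref{a2} give points of $\mathcal M$,
arbitrarily close to $\lambda_0$, at which $a_2\ne0$.

At such a point $d(s)/s\to-a_2$ as $s\to0^+$. Fix a small $s'$ with $a_2d(s')<0$.
Keeping $a_0=0$, make $a_1$ slightly nonzero with $a_1a_2<0$. The sign of $d(s')$
persists. By \eqref{d}, $d(s)/s$ now tends to $+\infty$ if $a_1<0$, and to
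$-(1+a_2)<0$ if $a_1>0$. So $a_2d(s'')>0$ for some $s''<s'$. Finally, make $a_0$
slightly nonzero with $a_0a_2>0$, so that $a_2d(0^+)<0$.

The analytic function $d$ now changes sign twice in $(0,s')$. This gives two limit
cycles as close to $\Gamma$ as we wish, and Theorem~\ref{thmA} is proved. \qed

\medskip
\noindent\emph{Proof of Corollary~\ref{cor}.}
No periodic orbit surrounds a saddle, so Theorem~\ref{thmB}(i) gives the bound one.
To attain it, apply Step 5 to the loop of $\dot x=y$, $\dot y=x-x^2$. At a point of
$\mathcal M$ with $a_2\neq0$, keep $a_1=0$ and make $a_0$ slightly nonzero with
$a_0a_2<0$. The saddle remains weak, and $d$ changes sign. \qed

\end{document}
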